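# The instanton gas as a limit of the two-dimensional Heisenberg model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical Heisenberg model on the $N\times N$ torus at inverse temperature $\beta$, with $(\log N)^{26}\le\beta\ll N^2$. We find the exact asymptotic probability that the spin field is close in $L^2$ to a given compact family of instantons, that is, of holomorphic maps of degree $q$. The zeros and poles of the instanton are distributed as the Coulomb gas predicted in 1979 by Fateev, Frolov and Schwarz and by Berg and Lüscher. The fugacity is $16\sqrt2\,e^{\pi/2-1}\beta e^{-2\pi\beta}$, and the fluctuations around the instanton are Gaussian.

## 1. Introduction

### 1.1. Implications of the main result

Let $\mathbb T=\mathbb C/(\mathbb Z+i\mathbb Z)$, and let $\Lambda\subset\mathbb T$ be the square lattice of mesh $1/N$. The classical Heisenberg model, or lattice $O(3)$ sigma model, is the probability measure
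$$
\mathbb P(ds)=\mathcal Z_N^{-1}e^{-\beta H_N(s)}\prod_{x\in\Lambda}ds_x,\qquad H_N(s)=\frac12\sum_{\{x,y\}:\,x\sim y}|s_x-s_y|^2,
\tag{1.1}
$$
where $ds_x$ is the area measure on $S^2$. The continuum energy $\frac12\int|\nabla u|^2$ is minimized among maps of degree $q$ by the holomorphic ones, the *instantons* of Belavin and Polyakov [BP].

Fateev, Frolov and Schwarz [FFS] and Berg and Lüscher [BL] replaced the formal path integral near an instanton by a Gaussian integral. They found that the zeros and poles of the instanton behave as a two-component Coulomb gas. To our knowledge, this prediction has not been derived from the Gibbs measure (1.1). The main obstacle is that the continuum picture needs $\beta\ll N^2$. In that regime the thermal energy, of order $N^2/\beta$, is much larger than the energy of the instanton, and the non-Gaussian part of the free energy diverges.

Our theorem has the following consequences.

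(i) The predicted Coulomb gas is the limit of (1.1) near every compact family of instantons. The lattice may have side as large as $\exp(\beta^{1/26})$.

(ii) Apart from a prefactor $1/\beta$, the parameters enter only through $N\beta e^{-2\pi\beta}$. This is the scale predicted by asymptotic freedom, and we obtain its constant.

(iii) The condition $\beta\ll N^2$ is sharp. When $\beta/N^2$ has a positive limit, an explicit correction appears.

(iv) Given the instanton, the fluctuations are Gaussian, with the inverse Jacobi operator as covariance.

### 1.2. Main result

Identify $S^2$ with the Riemann sphere through a stereographic coordinate $w$. For $q\ge2$, let $\mathcal M_q$ be the set of holomorphic maps $u:\mathbb T\to S^2$ of degree $q$. (There are none of degree one.) Such a map is an elliptic function
$$
w(z)=c\prod_{j=1}^q\frac{\vartheta(z-a_j)}{\vartheta(z-b_j)},\qquad \sum_j a_j=\sum_j b_j,\quad a_i\ne b_j\text{ in }\mathbb T,\quad c\in\mathbb C^*,
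\tag{1.2}
$$
where
$$
\vartheta(z)=2e^{-\pi/6}\sin(\pi z)\prod_{n\ge1}(1-e^{-2\pi n+2\pi iz})(1-e^{-2\pi n-2\pi iz}).
$$
The function $d(z)=e^{-\pi(\operatorname{Im}z)^2}|\vartheta(z)/\vartheta'(0)|$ is periodic, and $d(z)\sim|z|$ as $z\to0$. Define the Coulomb gas measure on $\mathcal M_q$ by
$$
d\nu_q=\frac1{(q!)^2}\,\frac{\prod_{i<j}d(a_i-a_j)^2\,d(b_i-b_j)^2}{\prod_{i,j}d(a_i-b_j)^2}\;\frac{d^2c}{|c|^2}\prod_{j=1}^qd^2a_j\prod_{j=1}^{q-1}d^2b_j .
\tag{1.3}
$$

We regard a function on $\Lambda$ as a function on $\mathbb T$ that is constant on the square of side $1/N$ centered at each site. Thus $s$ and $\mathcal M_q$ both lie in $L^2=L^2(\mathbb T;\mathbb R^3)$. For $s$ near $\mathcal M_q$, let $\pi(s)$ be a measurably chosen nearest point of $\mathcal M_q$.

The Jacobi operator $J_u$ acts on vector fields tangent to $S^2$ along $u$, and has quadratic form $\int|\nabla v|^2-|\nabla u|^2|v|^2$. Let $G_u$ be the inverse of $J_u$ on the tangent fields orthogonal to $\ker J_u$, extended by zero to the rest of $L^2$. Finally, set
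$$
\lambda_\beta=16\sqrt2\,e^{\pi/2-1}\beta e^{-2\pi\beta},\qquad R(u)=\frac1{24}\int_{\mathbb T}|\partial_1^2u|^2+|\partial_2^2u|^2 .
$$

**Theorem 1.1.** *Let $q\ge2$ and let $K_0\subset\mathcal M_q$ be compact. There is $\delta>0$ such that the following holds with $U=\{f\in L^2:\operatorname{dist}(f,K_0)<\delta\}$. Let $N\to\infty$ through even integers, and suppose that*
$$
\beta\ge(\log N)^{26},\qquad \beta/N^2\to\alpha\in[0,\infty).
$$
*Then, for every bounded continuous $F:L^2\to\mathbb R$ vanishing outside $U$ and every $h\in C^\infty(\mathbb T;\mathbb R^3)$,*
$$
\frac{8\pi^2\beta}{(\lambda_\beta N)^{2q}}\;\mathbb E\Big[F(s)\,e^{i\sqrt\beta\langle s-\pi(s),h\rangle}\Big]\longrightarrow\int_{\mathcal M_q}F(u)\,e^{-\frac12\langle h,G_uh\rangle}\,e^{\alpha R(u)}\,d\nu_q(u).
$$

For example, let $\alpha=0$, and let $A$ be a Borel set with closure in $U$, with $\nu_q(A)>0$ and $\nu_q(\partial A)=0$. Then
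$$
\mathbb P(s\in A)\sim\frac{(\lambda_\beta N)^{2q}}{8\pi^2\beta}\,\nu_q(A).
$$
No regularity is imposed on the spins at the lattice scale. Negative degrees follow by reflection.

### 1.3. Related results

**Remark 1.2.** The continuum one-loop measure on a torus was computed by Richard and Rouet [RR] and by Walsh [Wa]. We rederive it in Section 6 because we need its normalization. What is new here is its derivation from (1.1). Nguyen [Ng] recently showed, at the level of formal path integrals, that the one-loop measure is exact in a different model, where non-holomorphic fields are discarded.

**Remark 1.3.** The mass predicted for the $O(3)$ model by Hasenfratz, Maggiore and Niedermayer [HMN], converted to lattice units with Parisi's factor [Pa], is $\frac8e\sqrt{32}\,e^{\pi/2}\,2\pi\beta e^{-2\pi\beta}$. This equals $4\pi\lambda_\beta$. We do not use or prove that prediction.

**Remark 1.4.** The measure $\nu_q$ has infinite mass, so some restriction to compact families is necessary. We make no claim about the total probability of a topological sector, which is expected to be dominated by lattice-scale defects [Lü]. The exponent $26$ is not optimized. Our proof does not reach the regime $\beta\asymp\log N$ of the interacting continuum limit, where higher-loop corrections should contribute.

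### 1.4. Structure of the proof

**Step 1 (Proposition 3.1).** Gaussian domination upgrades $L^2$-closeness to an instanton to uniform closeness. The exceptional probability is negligible even compared with $e^{-4\pi q\beta}$.

**Step 2 (Lemmas 3.3 and 3.4).** We insert collective coordinates along $\mathcal M_q$, and do the same along the constant maps to evaluate $\mathcal Z_N$.

**Step 3 (Lemma 4.2).** Near a constant map, conditioning on one transverse spin component leaves a log-concave measure that is almost Gaussian. Using this once for each component, we couple the field with two independent Gaussian free fields.

**Step 4 (Proposition 5.1).** A moving frame writes the measure near an instanton as a tilt of the measure near a constant. The divergent free energy cancels in this representation. The remaining errors are controlled by the coupling and by reflection symmetry.

**Step 5 (Propositions 6.1 and A.1).** We evaluate the resulting lattice determinant and identify $\nu_q$.

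### 1.5. Comments on the literature

Exponential decay of correlations in the planar Heisenberg model was recently proved in [O1, DHY], and a massive continuum limit is constructed in [O2]. The local Gaussian limit at low temperature is due to Aru, Garban and Sepúlveda [AGS]. Garban and de Montgolfier [GM] developed a regularity theory for lattice harmonic maps and the associated low temperature states. These results concern typical configurations, while Theorem 1.1 concerns events of exponentially small probability.

Laplace's method around a manifold of minimizers was developed for Gaussian integrals by Ellis and Rosen [ER]. In Section 3 the constraint turns the first variation into a quadratic term, as the mass constraint does in the work of Seong and Sosoe [SS] on the focusing $\Phi^4$ measure. Conditioning on one component to obtain an XY model is a known device [PS, AGS], as is the use of convexity for the XY model at low temperature [NW]. Appendix A follows the heat kernel approach to discrete determinants of [CJK, IK], where the connection is trivial or flat.

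## 2. Notations and preliminary lemmas

### 2.1. Notations

Throughout,
$$
\ell=\log N,\qquad r=\ell^{-9},\qquad \ell^{26}\le\beta\le CN^2,
$$
and $N$ is large. Constants may depend on $q,K_0,F,h$ and the last bound. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb T)$, and $\langle f\rangle$ for the mean of $f$. The $L^m$ norm of a random variable is $\|\cdot\|_m$, always with $m\ge2$.

Edges $e=(x,y)$ point in the positive coordinate directions. We put $\nabla_ef=f_y-f_x$ and $\bar f_e=(f_x+f_y)/2$. The Laplacian is normalized by $\langle f,-\Delta_Nf\rangle=\sum_e|\nabla_ef|^2$. The sample of a smooth $f$ on $\Lambda$ is $f^N$. Since the squares are centered, $\langle f^N-f,h\rangle=O(N^{-2})$ for smooth $h$.

Let $\mathcal H$ be $\mathbb R^\Lambda$ with the norm $\|v\|_{\mathcal H}^2=\sum_e|\nabla_ev|^2+\langle v\rangle^2$, and let $|\cdot|_*$ be the dual norm. By Fourier expansion, for any orthonormal basis $(v_n)$ of $\mathcal H$,
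$$
\|v\|\le C\|v\|_{\mathcal H},\qquad \sum_nv_n(x)^2\le C\ell,\qquad \|v\|_\infty^2\le C\ell\|v\|_{\mathcal H}^2.
\tag{2.1}
$$

### 2.2. Three probabilistic inequalities

*Gaussian domination* [FSS]. For $N$ even and any $v:\Lambda\to\mathbb R^3$,
$$
\mathbb E\exp\big(\beta\langle-\Delta_Nv,s\rangle\big)\le e^{\beta H_N(v)}.
\tag{2.2}
$$

*Caffarelli's theorem* [Ca] (see also [Ko]). Let $e^{-V_1}$ and $e^{-V_2}$ be probability densities on a Euclidean space, with $D^2V_1\le\kappa_1$ and $V_2-\kappa_2|x|^2/2$ convex, where $V_2$ may take the value $+\infty$. Then the Brenier map from the first to the second is $\sqrt{\kappa_1/\kappa_2}$-Lipschitz.

*The Maurey–Pisier inequality* [Pi]. If $X$ is a standard Gaussian vector and $f$ is Lipschitz, then
$$
\|f(X)-\mathbb Ef(X)\|_m\le C\sqrt m\,\big\||\nabla f(X)|\big\|_m.
\tag{2.3}
$$

### 2.3. The instanton manifold

For $u\in\mathcal M_q$ put $B=\frac12|\nabla u|^2$. Then $|\partial_1u|^2=|\partial_2u|^2=B$, $\partial_1u\cdot\partial_2u=0$, $-\Delta u=2Bu$ and $\int B=4\pi q$. Taylor expansion gives, locally uniformly in $u$,
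$$
-\Delta_Nu^N=2(Bu)^N+O(N^{-2}),\qquad H_N(u^N)=4\pi q-N^{-2}R(u)+O(N^{-4}).
\tag{2.4}
$$

The line bundle $u^*TS^2$ has degree $2q$ and curvature $B$. If $D$ is its connection, then $|\nabla v|^2=|Dv|^2+B|v|^2$, so
$$
J_u=D^*D-B=4\bar\partial^*\bar\partial\ge0.
$$
By Riemann–Roch, $\ker J_u$ has real dimension $4q$. The set $\mathcal M_q$ is a smooth manifold with $T_u\mathcal M_q=\ker J_u$, and we give it the $L^2$ metric and its volume $d\mathrm{vol}$. Let $Z_1,\dots,Z_{4q}$ be an orthonormal basis of $\ker J_u$, and let $\Pi_u$ be the orthogonal projection onto this space.

Any sequence of holomorphic maps of degree at most $q$ has a subsequence along which the degree is constant and the zeros, poles and constants in (1.2) converge, with $c=0,\infty$ allowed. This subsequence converges in $L^2$ to a holomorphic map, and the convergence is smooth unless the degree drops. In particular, the maps of degree less than $q$ form an $L^2$-compact set. It follows that $\mathcal M_q$ is embedded in $L^2$, and that
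$$
K=\{u\in\mathcal M_q:\operatorname{dist}(u,K_0)\le\delta_1\}
$$
is compact in $C^\infty$ for small $\delta_1$. We fix such a $\delta_1$. All estimates below are uniform in $u\in K$.

Let $\mathcal V_N$ be the space of $v:\Lambda\to\mathbb R^3$ with $v_x\perp u(x)$ for all $x$. On $\mathcal V_N$ define $J_N$, $\Pi_N$ and $\mathcal A_N$ by
$$
\langle v,J_Nv\rangle=\sum_e|\nabla_ev|^2-2\langle B_N,|v|^2\rangle,\qquad \Pi_Nv=\sum_k\langle v,Z_k^N\rangle Z_k^N,\qquad\mathcal A_N=J_N+\Pi_N,
$$
where $B_N=-\frac12u^N\cdot\Delta_Nu^N=B^N+O(N^{-2})$. Write $\det'J_N$ for the product of the eigenvalues of $J_N$ other than the lowest $4q$.

**Lemma 2.1.** (i) *For each $k$, the $k$-th eigenvalue of $J_N$ converges to that of $J_u$. For all $k$ and $N$ it is at least $ck-C$.*

(ii) *We have $\mathcal A_N\ge c$ and $\det\mathcal A_N=(1+o(1))\det'J_N$.*

(iii) *If $h'=h-\Pi_uh$, then $\sup_{v\in\mathcal V_N}\big(2\langle h',v\rangle-\langle v,\mathcal A_Nv\rangle\big)\to\langle h,G_uh\rangle$.*

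*Proof.* By compactness of $K$, it suffices to treat convergent sequences $u_N\to u$. A sequence $v_N\in\mathcal V_N$ with $\|v_N\|^2+\sum_e|\nabla_ev_N|^2$ bounded is precompact in $L^2$. Its limits are tangent $H^1$ fields, and the forms of $J_N$ and $\mathcal A_N$ are lower semicontinuous along it. Conversely, sampling and projecting a smooth tangent field gives a sequence along which the forms converge.

These two facts and the min–max principle give the convergence in (i), the bound $\mathcal A_N\ge c$, and (iii). The lower bound in (i) follows from min–max comparison with $-\Delta_N$.

Let $\Pi_N'$ be the spectral projection of $J_N$ onto its lowest $4q$ eigenvalues. The corresponding eigenvectors converge along subsequences to an orthonormal basis of $\ker J_u$. Hence $\Pi_N'-\Pi_N$ tends to zero in norm, and its rank is at most $8q$. Therefore $\det\mathcal A_N\sim\det(J_N+\Pi_N')\sim\det'J_N$. ∎

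## 3. Reduction to a neighborhood of the instanton manifold

Put $Y_u(s)=(\langle s,Z_k^N\rangle)_{k\le4q}$. Let $\varepsilon$ be the constant of Lemma 3.2 below, and fix $\delta<\min(\delta_1/8,\varepsilon/2)$. If $\operatorname{dist}(s,K_0)<3\delta$, then $\pi(s)$ lies in the interior of $K$, and $s-\pi(s)$ is orthogonal to $T_{\pi(s)}\mathcal M_q$. In particular,
$$
Y_{\pi(s)}(s)=O(N^{-1}).
\tag{3.1}
$$
Define
$$
\mathcal T=\Big\{s\in U:\max_{x\in\Lambda}|s_x-\pi(s)(x)|\le r/2\Big\}.
$$

**Proposition 3.1.** *We have $\mathbb P(s\in U\setminus\mathcal T)\le\exp(-4\pi q\beta-c\ell^7)$.*

We first prove a deterministic estimate. Let $L_\varepsilon=\min(-\Delta_N,1/\varepsilon)$, defined by the spectral theorem.

**Lemma 3.2.** *There is $\varepsilon\in(0,1/4)$ with the following property. If $N\ge1/\varepsilon$, $u\in K$, $s\in(S^2)^\Lambda$, and $f=s-u^N$ satisfies $\|f\|\le\varepsilon$, then*
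$$
(1-2\varepsilon)\langle f,L_\varepsilon f\rangle-2\langle B_N,|f|^2\rangle+|Y_u(s)|^2\ge\varepsilon\|f\|^2.
$$

*Proof.* Otherwise there are counterexamples $f_n\neq0$ with $\varepsilon_n\to0$ and $u_n\to u$. Put $v_n=f_n/\|f_n\|$. Then $\langle v_n,L_{\varepsilon_n}v_n\rangle\le C$. So the discrete Fourier modes of $v_n$ with frequency above $M$ carry mass at most $C(M^{-2}+\varepsilon_n)$, and a subsequence converges in $L^2$ to some $v$ with $\|v\|=1$.

Since $Y_u(s)=(\langle f,Z_k^N\rangle)_k$, Fatou's lemma gives
$$
\int|\nabla v|^2-2B|v|^2+\|\Pi_uv\|^2\le0.
$$
The constraint $|s_x|=1$ reads $u^N\cdot f=-\frac12|f|^2$. Hence $\|u_n^N\cdot v_n\|_{L^1}=\frac12\|f_n\|\to0$, and $v$ is tangent along $u$. This contradicts $J_u+\Pi_u>0$. ∎

*Proof of Proposition 3.1.* Take an $N^{-1}$-net of $K$ with at most $CN^{4q}$ points. By (3.1), $U\setminus\mathcal T$ is covered by the events
$$
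E_{u,x}=\{\|f\|\le\varepsilon,\ |Y_u(s)|\le C/N,\ |f_x|\ge r/4\},\qquad f=s-u^N,
$$
with $u$ in the net and $x\in\Lambda$. Fix $u$ and $x$, and introduce the finite measure
$$
d\tilde{\mathbb P}=\exp\big(\beta H_N(u^N)+\beta\langle-\Delta_Nu^N,f\rangle\big)\,d\mathbb P.
$$
By (2.4) and the constraint, $\langle-\Delta_Nu^N,f\rangle=-\langle B_N,|f|^2\rangle+O(N^{-2})$. Since $\beta\le CN^2$,
$$
d\mathbb P\le C\exp\big(-4\pi q\beta+\beta\langle B_N,|f|^2\rangle\big)\,d\tilde{\mathbb P}.
\tag{3.2}
$$

Applying (2.2) to $u^N+v$ gives $\int e^{\beta\langle-\Delta_Nv,f\rangle}d\tilde{\mathbb P}\le e^{\beta H_N(v)}$ for every $v$. We average this bound over a Gaussian $v$. For any quadratic form $\mathfrak a$ with $0\le\mathfrak a\le(1-\varepsilon)(-\Delta_N)$, this yields
$$
\int e^{\beta\mathfrak a(f)/2}d\tilde{\mathbb P}\le\det(I-\tilde{\mathfrak a})^{-1/2}\le e^{C\operatorname{Tr}\tilde{\mathfrak a}},
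\tag{3.3}
$$
where $\tilde{\mathfrak a}=(-\Delta_N)^{-1/2}\mathfrak a(-\Delta_N)^{-1/2}$ acts on functions of mean zero.

By (2.1), there is $C_0\ge1$ with $|f_x-\langle f\rangle|^2\le C_0\ell\langle f,-\Delta_Nf\rangle$. So (3.3) applies to
$$
\mathfrak a(f)=(1-2\varepsilon)\langle f,L_\varepsilon f\rangle+\frac{\varepsilon}{C_0\ell}|f_x-\langle f\rangle|^2,
$$
for which $\operatorname{Tr}\tilde{\mathfrak a}\le C\ell$. On $E_{u,x}$, Lemma 3.2 and $|\langle f\rangle|\le\|f\|$ give
$$
\mathfrak a(f)\ge2\langle B_N,|f|^2\rangle+cr^2/\ell-CN^{-2}.
$$
By (3.2) and (3.3), $\mathbb P(E_{u,x})\le N^C\exp(-4\pi q\beta-c\beta r^2/\ell)$. Since $\beta r^2/\ell\ge\ell^7$, a union bound completes the proof. ∎

We now introduce collective coordinates. Let $\chi_u(s)$ be the indicator of $\{\max_x|s_x-u(x)|\le r\}$, let $K'=\{u\in\mathcal M_q:\operatorname{dist}(u,K_0)\le2\delta\}$, and put
$$
I(s)=\Big(\frac\beta{2\pi}\Big)^{2q}\int_{K'}\chi_u(s)\,e^{-\beta|Y_u(s)|^2/2}\,d\mathrm{vol}(u).
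$$

**Lemma 3.3.** *We have $I\le1+o(1)$ uniformly on $U$, and $I=1+o(1)$ uniformly on $\mathcal T$.*

*Proof.* Let $s\in U$. If $\chi_u(s)=1$, then $\|s-u\|\le2r$, so $u\in K'$ and $\|u-\pi(s)\|\le4r$. Take normal coordinates $t$ centered at $\pi(s)$, and a smooth orthonormal frame $Z_k$ equal to the coordinate frame at $t=0$. Only $|t|\le Cr$ contributes to $I(s)$.

Suppose that some $u$ contributes. Differentiating $\langle u,Z_k\rangle=0$, we obtain throughout this ball
$$
\partial_{t_l}\langle s,Z_k^N\rangle=\langle u,\partial_{t_l}Z_k\rangle+O(r)=-\delta_{kl}+O(r).
$$
So $t\mapsto Y_u(s)$ is injective with Jacobian $1+O(r)$, which gives the upper bound. If $s\in\mathcal T$, then $\chi_u(s)=1$ for $|t|\le cr$. By (3.1), the image of this ball contains the ball of radius $cr/2$ about $0$. The lower bound follows because $\beta r^2\to\infty$. ∎

For $\xi=(\xi^1,\xi^2)$ in the cube $\Omega=([-r,r]^2)^\Lambda$, set $\sigma_x=(\xi_x,\sqrt{1-|\xi_x|^2})\in S^2$. Our reference probability measure on $\Omega$ is
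$$
\mu(d\xi)=\mathcal Z_0^{-1}\exp\Big(-\beta H_N(\sigma)-\frac\beta2|\langle\xi\rangle|^2\Big)\prod_xd\sigma_x .
$$
Write $\chi(\xi)$ for the indicator of $\{\max_x|\sigma_x-e_3|\le r\}$, where $e_3=(0,0,1)$.

**Lemma 3.4.** *We have $2\beta\,\mu(\chi=1)\,\mathcal Z_0/\mathcal Z_N\to1$.*

*Proof.* For $n\in S^2$, viewed as a constant map, put
$$
I_0(s)=\frac\beta{2\pi}\int_{S^2}\chi_n(s)\,e^{-\beta|\langle s\rangle\times n|^2/2}\,dn.
$$
If $\chi_n(s)=1$, then $|\langle s\rangle-n|\le r$. Hence $I_0\le1+o(1)$ everywhere, and $I_0=1+o(1)$ when $\max_x|s_x-\langle s\rangle|\le r/4$. By (2.1) and (2.2), the latter event fails with probability at most $CN^2e^{-c\beta r^2/\ell}$. Thus $\mathbb EI_0\to1$. By rotation invariance, $\mathbb EI_0=2\beta\mu(\chi=1)\mathcal Z_0/\mathcal Z_N$. ∎

## 4. Conditional measures and the Gaussian coupling

The measure $\mu$ is invariant under the reflections $\xi^i\mapsto-\xi^i$ and under the exchange of $\xi^1$ and $\xi^2$. Define the two longitudes $\theta^i=\arctan(\xi^i/\sigma^3)$.

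### 4.1. Conditioning on one component

Condition on $\xi^2=\phi$, and put $\rho=\sqrt{1-\phi^2}$. Then $\xi^1=\rho\sin\theta^1$, $\sigma^3=\rho\cos\theta^1$ and $d\sigma_x=d\phi_x\,d\theta^1_x$. So $\theta^1$ has conditional density proportional to $e^{-\beta V_\phi}$ on the box $\mathcal B_\phi$, where
$$
V_\phi(\theta)=\sum_e\rho_x\rho_y(1-\cos\nabla_e\theta)+\frac12\langle\rho\sin\theta\rangle^2,\qquad \mathcal B_\phi=\prod_x\{|\theta_x|\le\arcsin(r/\rho_x)\}.
$$
This box lies between the cubes $\{\|\theta\|_\infty\le r\}$ and $\{\|\theta\|_\infty\le2r\}$.

Let $\kappa$ be an even cutoff, equal to $1$ on $[-4r,4r]$ and supported in $[-8r,8r]$, with $\kappa^{(k)}=O(r^{-k})$. We extend $V_\phi$ from $\mathcal B_\phi$ to all of $\mathcal H$ by
$$
\begin{aligned}
\tilde V_\phi(\theta)=\frac12\|\theta\|_{\mathcal H}^2&+\sum_e\kappa(\nabla_e\theta)\Big(\rho_x\rho_y(1-\cos\nabla_e\theta)-\frac12(\nabla_e\theta)^2\Big)\\
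&+\frac12\big\langle\kappa(\theta)(\rho\sin\theta-\theta)\big\rangle\big\langle\kappa(\theta)(\rho\sin\theta+\theta)\big\rangle .
\end{aligned}
$$
Each edge term has second derivative $O(r^2)$. The two functions averaged in the last term have $k$-th derivatives $O(r^{3-k})$ and $O(r^{1-k})$ respectively. By (2.1), the even function $\tilde V_\phi$ therefore satisfies
$$
\big|D^2\tilde V_\phi(\theta)[v,v]-\|v\|_{\mathcal H}^2\big|\le Cr^2\|v\|_{\mathcal H}^2.
\tag{4.1}
$$

Let $j_e=\sigma_x\times\sigma_y$ be the spin current, and set
$$
k^1_e=j^1_e+\nabla_e\theta^2,\qquad k^2_e=j^2_e-\nabla_e\theta^1.
$$
Write $d_1$ for the differential in $\theta^1$ at fixed $\xi^2$.

**Lemma 4.1.** *Under $\mu$, every smooth $f$ that is odd in $\xi^1$ satisfies*
$$
\|f\|_m\le C\sqrt{m/\beta}\,\big\||d_1f|_*\big\|_m,
\tag{4.2}
$$
*and likewise with the two components exchanged. In particular, for $i=1,2$ and deterministic $c_e$,*
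$$
\|\xi_x\|_m\le C\sqrt{m\ell/\beta},\qquad \Big\|\sum_ec_ek^i_e\Big\|_m\le C\sqrt{m/\beta}\,\Big\|\Big(\sum_ec_e^2(|\xi_x|^4+|\xi_y|^4)\Big)^{1/2}\Big\|_m.
\tag{4.3}
$$

*Proof.* By (4.1) and Caffarelli's theorem, the conditional law of $\sqrt\beta\theta^1$ is a $2$-Lipschitz image of the standard Gaussian on $\mathcal H$. The conditional mean of $f$ vanishes, so (2.3) gives (4.2).

We have $d_1\xi^1_x(v)=\sigma^3_xv_x$. Also $j^2_e=\rho_x\rho_y\sin\nabla_e\theta^1$, and so
$$
d_1k_e^2(v)=(\rho_x\rho_y\cos\nabla_e\theta^1-1)\nabla_ev=O(|\xi_x|^2+|\xi_y|^2)\nabla_ev.
$$
This proves (4.3) for $\xi^1$ and $k^2$. The other two cases follow by exchange. ∎

### 4.2. Construction of the coupling

Let $T_\phi:\mathcal H\to\mathcal H$ be the Brenier map from the standard Gaussian to the law of $\sqrt\beta\theta$ under the probability measure proportional to $e^{-\beta\tilde V_\phi}$. It is odd, by uniqueness, and measurable in $\phi$, by stability of optimal maps.

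By (4.1) and Caffarelli's theorem, both $T_\phi$ and its inverse are $(1+Cr^2)$-Lipschitz. Since $DT_\phi$ is symmetric and positive, it follows that
$$
T_\phi-\mathrm{Id}\ \text{ is odd and $Cr^2$-Lipschitz on }\mathcal H.
\tag{4.4}
$$

Let $X^1,X^2$ be standard Gaussians on $\mathcal H$, and let $\phi_0$ have the law of $\xi^1$ under $\mu$, all three independent. Define, in this order,
$$
\psi=\beta^{-1/2}T_{\phi_0}(X^2),\qquad \mathcal G_2=\{\psi\in\mathcal B_{\phi_0}\},\qquad \phi=\mathbf 1_{\mathcal G_2}\sqrt{1-\phi_0^2}\,\sin\psi,
$$
$$
\theta=\beta^{-1/2}T_\phi(X^1),\qquad\mathcal G_1=\{\theta\in\mathcal B_\phi\}.
$$
On $\mathcal G_1\cap\mathcal G_2$ put $\xi=(\sqrt{1-\phi^2}\sin\theta,\ \phi)\in\Omega$, so that $\theta^1=\theta$. Let $\mathcal G=\mathcal G_1\cap\mathcal G_2\cap\{\chi(\xi)=1\}$. Note that $X^1$ is independent of $(X^2,\phi_0,\phi)$. We use $\mathbf P$ and $\mathbf E$ on this auxiliary space.

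**Lemma 4.2.** *We have $\mathbf P(\mathcal G^c)\le e^{-c\ell^7}$. The law of $\xi$ restricted to $\mathcal G$ lies between $(1-e^{-c\ell^7})\chi\mu$ and $\chi\mu$. In particular, $\mu(\chi=1)\to1$. Moreover,*
$$
\|\mathbf 1_{\mathcal G_2}(\sqrt\beta\phi_x-X_x^2)\|_m+\|\mathbf 1_{\mathcal G}(\sqrt\beta\xi^1_x-X^1_x)\|_m\le Cr^2\sqrt{m\ell}.
\tag{4.5}
$$

*Proof.* By (2.1) and (4.4), each coordinate of $T_\phi(X)$ is an odd $C\sqrt\ell$-Lipschitz function of $X$. Hence, uniformly in $\phi$, the event $\|\theta\|_\infty>r/2$ has conditional probability at most $2N^2e^{-c\beta r^2/\ell}$. The same holds for $\psi$ given $\phi_0$. Outside these two events $\mathcal G$ occurs, which proves the first claim.

Restricting the extended measure to the box recovers the conditional law under $\mu$. So the joint law of $(\phi_0,\phi,\xi^1)$ on $\mathcal G_1\cap\mathcal G_2$ is
$$
\mu(d\phi_0)\;\mathbf P(\mathcal G_2\mid\phi_0)\,\mu(d\xi^2=d\phi\mid\xi^1=\phi_0)\;\mathbf P(\mathcal G_1\mid\phi)\,\mu(d\xi^1\mid\xi^2=\phi).
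$$
Without the two factors $\mathbf P(\cdot\mid\cdot)$, integrating out $\phi_0$ gives exactly $\mu$. This proves the second claim.

Finally, (2.3) and (4.4) give $\|(T_\phi X-X)_x\|_m\le Cr^2\sqrt{m\ell}$. We also have $|\phi_x-\psi_x|\le Cr^2|\psi_x|$ on $\mathcal G_2$, and $|\xi_x^1-\theta_x|\le Cr^2|\theta_x|$ on $\mathcal G$. These bounds imply (4.5). ∎

## 5. Gaussian limit around an instanton

Write $\det'(-\Delta_N)$ for the product of the nonzero eigenvalues of the scalar Laplacian.

**Proposition 5.1.** *Let $F$ be bounded and continuous on $L^2$, and let $\Psi(s)=F(s)e^{i\sqrt\beta\langle s-\pi(s),h\rangle}$. Uniformly in $u\in K'$,*
$$
\mathbb E\Big[\Psi(s)\chi_u(s)e^{-\beta|Y_u(s)|^2/2}\Big]=\frac{e^{-\beta H_N(u^N)}}{2\beta}\,\frac{\det'(-\Delta_N)}{(\det'J_N)^{1/2}}\Big(F(u)e^{-\frac12\langle h,G_uh\rangle}+o(1)\Big).
$$

The proof is given at the end of this section.

### 5.1. Expansion in a moving frame

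Choose a regular value $n$ of $u$, and put $\Sigma=u^{-1}(n)$. Since $K$ is compact, finitely many choices of $n$ suffice, with $|u(z)-n|\ge c\operatorname{dist}(z,\Sigma)$ uniformly.

Stereographic coordinates give an orthonormal frame on $S^2\setminus\{n\}$ whose $k$-th derivatives are $O(|\cdot-n|^{-k})$. Pulling it back by $u$, we obtain $g_x\in SO(3)$ with $g_xe_3=u(x)$; at points of $\Sigma$ we choose $g_x$ arbitrarily subject to this condition. The first and second lattice differences of $g$ are $O(\omega_x)$ and $O(\omega_x^2)$, where
$$
\omega_x=\big(1+N\operatorname{dist}(x,\Sigma)\big)^{-1}.
$$
Let $\|v\|_\omega^2=\sum_x\omega_x^2|v_x|^2$. Since $\omega_x\ge c/N$ and $\sum_x\omega_x^2\le C\ell$, (2.1) and (4.3) give
$$
c\|v\|\le\|v\|_\omega\le C\ell\|v\|_{\mathcal H},\qquad\sum_n\|v_n\|_\omega^2\le C\ell^2,\qquad \big\|\|\xi\|_\omega\big\|_m\le C\ell\sqrt{m/\beta}.
\tag{5.1}
$$

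We write $g\xi=(g_x(\xi_x,0))_x\in\mathcal V_N$. The change of variables $s=g\sigma$ preserves area. So the left side of Proposition 5.1 equals
$$
\frac{\mathcal Z_0}{\mathcal Z_N}\int\Psi(g\sigma)\chi(\xi)e^{-\beta\mathcal E(\xi)}\mu(d\xi),\qquad\mathcal E=H_N(g\sigma)-H_N(\sigma)+\frac12|Y_u(g\sigma)|^2-\frac12|\langle\xi\rangle|^2 .
\tag{5.2}
$$

Split $g_x^{-1}g_y-I$ into its antisymmetric and symmetric parts. The symmetric part is $S_e=-\frac12(g_y-g_x)^T(g_y-g_x)$. Then, for some $A_e\in\mathbb R^3$,
$$
H_N(g\sigma)-H_N(\sigma)=\sum_eA_e\cdot j_e-\sum_e\sigma_x\cdot S_e\sigma_y.
$$
Here $A_e=O(\omega_x)$ and $S_e=O(\omega_x^2)$, and the lattice divergence of $A$ is $O(\omega_x^2)$. Summation by parts and $\bar v\nabla f=\nabla(vf)-\bar f\nabla v$ give
$$
\Big|\sum_eA_e\nabla_ef\Big|\le C\sum_x\omega_x^2|f_x|,\qquad\Big|\sum_eA_e\bar v_e\nabla_ef\Big|\le C\ell\|v\|_{\mathcal H}\|f\|_\omega .
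\tag{5.3}
$$
Define the antisymmetric bilinear form
$$
\Gamma(v,f)=\sum_eA_e^3(v_xf_y-v_yf_x)=\sum_eA_e^3(\bar v_e\nabla_ef-\bar f_e\nabla_ev).
$$
Then $\sum_eA_e^3j_e^3=\Gamma(\xi^1,\xi^2)$, and (5.3) gives
$$
|\Gamma(v,f)|\le C\ell\|v\|_{\mathcal H}\|f\|_\omega.
\tag{5.4}
$$

We now substitute $j^1=k^1-\nabla\theta^2$ and $j^2=k^2+\nabla\theta^1$. We replace $\theta^i$ by $\xi^i$ using the first bound in (5.3), and expand the terms $S_e$ to second order. Since $Y_u(g\sigma)$ is linear in $\xi$, the result is
$$
\mathcal E(\xi)=H_N(u^N)+\mathcal L(\xi)+\frac12\mathcal Q(\xi)+\sum_e(A_e^1k_e^1+A_e^2k_e^2)+O(r\|\xi\|_\omega^2).
\tag{5.5}
$$
Here $\mathcal L$ is linear, and
$$
\mathcal Q(\xi)=2\Gamma(\xi^1,\xi^2)+\mathcal Q_0(\xi),\qquad|\mathcal Q_0(v,v')|\le C\|v\|_\omega\|v'\|_\omega .
\tag{5.6}
$$

The last two terms of (5.5) vanish to third order at $\xi=0$. So $\mathcal L$ and $\mathcal Q$ can be read off from the expansion of $H_N$ at $g\sigma=g\xi+\sqrt{1-|\xi|^2}\,u^N$. By (2.4),
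$$
\mathcal L(\xi)=\langle-\Delta_Nu^N,g\xi\rangle=O(N^{-2}\|\xi\|),\qquad \|\xi\|_{\mathcal H^2}^2+\mathcal Q(\xi)=\langle g\xi,\mathcal A_Ng\xi\rangle .
\tag{5.7}
$$
We regard $\mathcal Q$ also as a symmetric operator on $\mathcal H^2$. By (5.7) and Lemma 2.1,
$$
\det(I+\mathcal Q)=\frac{\det\mathcal A_N}{\det'(-\Delta_N)^2}\sim\frac{\det'J_N}{\det'(-\Delta_N)^2}.
\tag{5.8}
$$

### 5.2. Estimate on the Gaussian weight

Let $X=(X^1,X^2)$ and $W=\det(I+\mathcal Q)^{1/2}e^{-\mathcal Q(X)/2}$, so that $\mathbf EW=1$.

**Lemma 5.2.** *With $t=\ell^{-6}$, we have $\mathbf EW^{1+t}\le C$.*

*Proof.* Let $y_n$ be the eigenvalues of $\mathcal Q$. By (5.1), (5.4) and (5.6), $|\mathcal Q(v,v')|\le C\ell\|v\|_{\mathcal H^2}\|v'\|_\omega$. Summing over an orthonormal basis gives $\sum_ny_n^2\le C\ell^4$.

For a lower bound on $y_n$, put $a=\langle gv,\mathcal A_Ngv\rangle$. Lemma 2.1 gives $\|gv\|^2+\sum_e|\nabla_e(gv)|^2\le Ca$. Hence $\|v\|_\infty^2\le C\ell a$ and $\|v\|_\omega^2\le C\ell^2a$. Since $|\nabla_ev|\le|\nabla_e(gv)|+C\omega_x|v_x|$, we get $\|v\|^2_{\mathcal H^2}\le C\ell^2a$. That is, $1+y_n\ge c\ell^{-2}$.

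Thus $t|y_n|/(1+y_n)\le1/2$, and
$$
2\log\mathbf EW^{1+t}=\sum_n\Big[t\log(1+y_n)-\log\Big(1+\frac{ty_n}{1+y_n}\Big)\Big]\le\sum_n\Big[\frac{ty_n^2}{1+y_n}+\frac{t^2y_n^2}{(1+y_n)^2}\Big].
$$
The right side is at most $C(t\ell^6+t^2\ell^8)\le C$. ∎

### 5.3. Error estimates

**Lemma 5.3.** *For all $m\ge2$,*
$$
\Big\|\mathbf 1_{\mathcal G}\Big(\beta\mathcal E(\xi)-\beta H_N(u^N)-\frac12\mathcal Q(X)\Big)\Big\|_m\le Cm\,r\ell^2=Cm\ell^{-7}.
$$

*Proof.* We estimate the terms of (5.5). By Lemma 4.2, bounds on functions of $\xi$ alone may be proved under $\mu$.

*The linear and higher-order terms.* By (5.7) and (5.1),
$$
\|\beta\mathcal L\|_m\le C\sqrt m\,\ell/N,\qquad \big\|\beta r\|\xi\|_\omega^2\big\|_m\le Cmr\ell^2.
$$
By (4.3) and $|\xi_x|\le2r$,
$$
\Big\|\beta\sum_eA_e^ik_e^i\Big\|_m\le C\sqrt{m\beta}\;r\,\big\|\|\xi\|_\omega\big\|_m\le Cmr\ell .
$$

*The form $\mathcal Q_0$.* By (4.5), $\mathbf 1_{\mathcal G}\|\sqrt\beta\xi-X\|_\omega$ has $L^m$ norm at most $Cr^2\ell\sqrt m$. So (5.6) gives
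$$
\|\mathbf 1_{\mathcal G}(\beta\mathcal Q_0(\xi)-\mathcal Q_0(X))\|_m\le Cmr^2\ell^2.
$$

*The form $\Gamma$.* On $\mathcal G$,
$$
\beta\Gamma(\xi^1,\xi^2)-\Gamma(X^1,X^2)=\beta\Gamma(\xi^1-\theta^1,\xi^2)+\Gamma(T_\phi X^1-X^1,\sqrt\beta\phi)+\Gamma(X^1,\sqrt\beta\phi-X^2).
$$
For the last two terms, replace $\mathbf 1_{\mathcal G}$ by $\mathbf 1_{\mathcal G_2}$ and condition on $(X^2,\phi_0)$. Both are odd functions of $X^1$. By (4.4) and (5.4), their Lipschitz constants are at most $Cr^2\ell\|\sqrt\beta\phi\|_\omega$ and $C\ell\|\sqrt\beta\phi-X^2\|_\omega$ respectively. By (2.3) and (4.5), each term has $L^m$ norm at most $Cmr^2\ell^2$.

It remains to treat $f=\Gamma(\xi^1-\theta^1,\xi^2)$, which is odd in $\xi^1$. We have $d_1f(v)=\Gamma((\sigma^3-1)v,\xi^2)$. We use the exact identity
$$
(\sigma_x^3-1)\xi_y^2-(\sigma_y^3-1)\xi_x^2=-j_e^1-\nabla_e\xi^2=-k_e^1+\nabla_e(\theta^2-\xi^2).
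$$
Writing $v_x$ and $v_y$ as $\bar v_e\mp\frac12\nabla_ev$, and using $\sigma^3-1=O(r^2)$, we find
$$
d_1f(v)=-\sum_eA_e^3\bar v_ek_e^1+\sum_eA_e^3\bar v_e\nabla_e(\theta^2-\xi^2)+O\big(r^2\|v\|_{\mathcal H}\|\xi\|_\omega\big).
$$
By (5.3), the second sum is $O(r^2\ell\|v\|_{\mathcal H}\|\xi\|_\omega)$. The squared dual norm of the first sum is $\sum_n\big(\sum_eA_e^3\bar v_{n,e}k_e^1\big)^2$. By Minkowski's inequality, (4.3) and (5.1), its $L^{m/2}$ norm is at most
$$
Cr^4\frac m\beta\sum_n\|v_n\|_\omega^2\le Cr^4\ell^2\frac m\beta .
$$
Therefore $\||d_1f|_*\|_m\le Cr^2\ell^2\sqrt{m/\beta}$, and (4.2) gives $\|\beta f\|_m\le Cmr^2\ell^2$. ∎

*Proof of Proposition 5.1.* When $\chi_u(s)=1$, we have $F(s)=F(u)+o(1)$ uniformly, since $K'$ is compact. The case $F=1$, $h=0$ controls the resulting error, so we may assume $F=1$.

Let $h'=h-\Pi_uh$. We have $\|\pi(s)-u\|\le2\|s-u\|$ and $s-\pi(s)\perp T_{\pi(s)}\mathcal M_q$. Since $\mathcal M_q$ is smooth, it follows that $\pi(s)-u=\Pi_u(s-u)+O(\|s-u\|^2)$. For $s=g\sigma$ this yields
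$$
\langle s-\pi(s),h\rangle=\langle g\xi,h'\rangle+O(\|\xi\|^2+N^{-2}).
$$
Combine this with (4.3), (4.5), Lemma 5.3 and $\beta\ge\ell^{26}$. On $\mathcal G$ we obtain
$$
\Psi(g\sigma)e^{-\beta\mathcal E(\xi)}=e^{-\beta H_N(u^N)}\det(I+\mathcal Q)^{-1/2}\,We^{i\langle gX,h'\rangle}e^{\mathcal D},
$$
where the complex error satisfies $\|\mathbf 1_{\mathcal G}\mathcal D\|_m\le Cm\ell^{-7}$ for all $m\ge2$.

Let $m_0=\ell^6+1$, the exponent conjugate to $1+\ell^{-6}$. Then
$$
\|\mathbf 1_{\mathcal G}e^{\mathcal D}-1\|_{m_0}\le\sum_{k\ge1}\frac{(Ckm_0\ell^{-7})^k}{k!}+\mathbf P(\mathcal G^c)^{1/m_0}=O(1/\ell).
$$
Lemma 5.2 and Hölder's inequality give $\mathbf E\big[W|\mathbf 1_{\mathcal G}e^{\mathcal D}-1|\big]\to0$. By Lemma 4.2, the integral in (5.2) is therefore
$$
e^{-\beta H_N(u^N)}\det(I+\mathcal Q)^{-1/2}\Big(\mathbf E\big[We^{i\langle gX,h'\rangle}\big]+o(1)\Big).
$$
By (5.7), under the weight $W$ the field $gX$ is Gaussian on $\mathcal V_N$ with covariance $\mathcal A_N^{-1}$. By Lemma 2.1(iii), the expectation tends to $e^{-\langle h,G_uh\rangle/2}$. Lemmas 3.4 and 4.2 give $\mathcal Z_0/\mathcal Z_N\sim1/(2\beta)$, and (5.8) completes the proof. ∎

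## 6. The one-loop measure

Let $\det_\zeta J_u$ be the zeta-regularized product of the nonzero eigenvalues of $J_u$, viewed as a *complex* linear operator. Put $\eta_n=e^{-\pi n/12}\prod_{k\ge1}(1-e^{-2\pi nk})$ and $\eta=\eta_1$.

**Proposition 6.1.** *On $\mathcal M_q$,*
$$
\frac{d\mathrm{vol}(u)}{\det_\zeta J_u}=\frac{(8\pi/e)^{2q}}{4\pi^2\eta^4}\,d\nu_q(u).
$$

Let $\mathfrak g(z)=e^{-\pi(\operatorname{Im}z)^2}|\vartheta(z)|$. The product formula for $\vartheta$ gives
$$
\mathfrak g=2\pi\eta^2d,\qquad\Delta\log\mathfrak g=2\pi(\delta_0-1),\qquad\int_{\mathbb T}\log\mathfrak g=0,\qquad\prod_{k=1}^{n-1}\mathfrak g(k/n)=n\eta_n^2/\eta^2 .
\tag{6.1}
$$
Give a holomorphic line bundle of degree $n\ge1$ a metric $|\cdot|_0$ of constant curvature. Then a holomorphic section with zeros $z_1,\dots,z_n$ has norm proportional to $\prod_j\mathfrak g(z-z_j)$. The sum $z_*\in\mathbb T$ of the zeros depends only on the bundle. We need the classical Frobenius determinant formula with its constant.

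**Lemma 6.2.** *If $S_1,\dots,S_n$ is a basis of holomorphic sections with Gram matrix $\mathbb G$, then*
$$
|\det S_j(z_k)|_0^2=(2n)^{n/2}\eta^{2n}\det\mathbb G\ \ \mathfrak g\Big(\sum_kz_k-z_*\Big)^2\prod_{k<l}\mathfrak g(z_k-z_l)^2 .
$$

*Proof.* In each variable the determinant is a section with $n-1$ evident zeros, and $z_*$ determines the last zero. So the formula holds up to a constant. All bundles of degree $n$ are translates of one another, so we may compute the constant with
$$
S_j(z)=\sum_{k\in\mathbb Z+j/n}e^{-\pi nk^2+2\pi inkz},\qquad|S|_0=e^{-\pi n(\operatorname{Im}z)^2}|S| .
$$
These sections are orthogonal, with squared norm $(2n)^{-1/2}$, so $(2n)^{n/2}\det\mathbb G=1$. Jacobi's triple product gives $\int\log|S_j|_0=\log\eta_n$.

Take $z_k=z+k/n$. Since $S_j(z_k)=e^{2\pi ijk/n}S_j(z)$, we have $|\det S_j(z_k)|_0=n^{n/2}\prod_j|S_j(z)|_0$. Take logarithms and integrate in $z$. By (6.1), the two sides give the same value, $n\log n+2n\log\eta_n$. ∎

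*Proof of Proposition 6.1.* Write $w=P/Q$, with $P$ and $Q$ the numerator and denominator in (1.2). These are sections of one line bundle of degree $q$, which we normalize so that
$$
|Q|_0=\prod_j\mathfrak g(z-b_j),\qquad|P|_0=c_*\prod_j\mathfrak g(z-a_j),\qquad c_*>0.
$$
The map $\delta w\mapsto Q^2\delta w$ identifies $u^*TS^2$ with the square of this bundle. The round metric becomes $4e^{-2\Phi}|\cdot|_0^2$, where $\Phi=\log(|P|_0^2+|Q|_0^2)$. The reference metric has curvature $B_0=4\pi q$, and $B=B_0+\Delta\Phi$.

Assume that the zeros and poles are simple, which excludes a null set. Let $S_1,\dots,S_{2q}$ be the sections corresponding to the coordinates $a_1,\dots,a_q,b_1,\dots,b_{q-1},\log c$. For a metric $e^{-2\varphi}|\cdot|_0^2$, let $\mathbb G_\varphi$ be their Gram matrix, let $J_\varphi=4\bar\partial^*\bar\partial$, and put
$$
\Xi(\varphi)=\det\mathbb G_\varphi/{\det}_\zeta J_\varphi.
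$$
The density we seek, in these coordinates, is $\Xi(\Phi-\log2)$.

*Dependence on the metric.* We recall Quillen's computation [Qu]. The operator $J_\varphi$ is unitarily equivalent to $\mathsf A^*\mathsf A$, where $\mathsf A=2e^{-\varphi}\bar\partial e^\varphi$, and $\mathsf A\mathsf A^*$ has trivial kernel. These two operators have the form $D^*D\mp B_\varphi$, with $B_\varphi=B_0+\Delta\varphi$. The difference of their heat kernels on the diagonal therefore tends to $B_\varphi/2\pi$ as time tends to zero.

Let $\Pi$ project onto $\ker\mathsf A$. Since $\delta\mathsf A=\mathsf A\,\delta\varphi-\delta\varphi\,\mathsf A$, we obtain
$$
\delta\log{\det}_\zeta J_\varphi=\frac1\pi\int B_\varphi\,\delta\varphi-2\operatorname{Tr}(\Pi\,\delta\varphi),\qquad\delta\log\det\mathbb G_\varphi=-2\operatorname{Tr}(\Pi\,\delta\varphi).
$$
Integrating these variations gives
$$
\Xi(\Phi-\log2)=2^{4q}\,\Xi(0)\exp\Big(-\frac1{2\pi}\int\Phi\,(B+B_0)\Big).
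\tag{6.2}
$$

Write $\Phi=\log(1+|w|^2)+\log|Q|_0^2$. The first term contributes
$$
\int B\log(1+|w|^2)=q\int_{S^2}\log(1+|w|^2)=4\pi q.
$$
For the second term, (6.1) gives
$$
\int B\log|Q|_0^2=\int\Phi\,\Delta\log|Q|_0^2=4\pi\sum_j\Phi(b_j)-B_0\int\Phi.
$$
Since $\Phi(b_j)=\log|P(b_j)|_0^2$, the exponential in (6.2) equals
$$
e^{-2q}c_*^{-4q}\prod_{i,j}\mathfrak g(a_i-b_j)^{-4}.
\tag{6.3}
$$

*The reference metric.* The nonzero eigenvalues of $J_0$ are the Landau levels $8\pi qn$, $n\ge1$, each of multiplicity $2q$. Hence $\det_\zeta J_0=(4q)^{-q}$.

Let $(p_1,\dots,p_{2q})=(a_1,\dots,a_q,b_1,\dots,b_q)$. Apply Lemma 6.2 with $n=2q$ at the points $p_1,\dots,p_{2q-1},z$, where $z$ is generic. The section $S_{2q}=PQ$ vanishes at every $p_k$. For $j,k<2q$ we have $S_j(p_k)=\pm\delta_{jk}(PQ)'(p_k)$. Thus the matrix is triangular, with
$$
|PQ(z)|_0=c_*\prod_k\mathfrak g(z-p_k),\qquad|(PQ)'(p_k)|_0=2\pi\eta^2c_*\prod_{l\ne k}\mathfrak g(p_k-p_l).
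$$
Here $z_*=\sum_kp_k$, so the factors containing $z$ cancel, and
$$
\Xi(0)=\eta^{-4q}(2\pi\eta^2)^{4q-2}c_*^{4q}\prod_{k<l}\mathfrak g(p_k-p_l)^2 .
\tag{6.4}
$$

Insert (6.3) and (6.4) into (6.2), and use $\mathfrak g=2\pi\eta^2d$. The result is $2^{4q}e^{-2q}(2\pi)^{2q-2}\eta^{-4}$ times the ratio of products in (1.3). Each map corresponds to $(q!)^2$ orderings of its zeros and poles, which proves the proposition. ∎

## 7. Proof of Theorem 1.1

Let $\Psi$ be as in Proposition 5.1, with $F$ vanishing outside $U$, and put $\mathcal N=(8\pi^2\beta)^{-1}(\lambda_\beta N)^{2q}$. Apply Fubini's theorem to the definition of $I$. Then use Propositions 5.1, A.1 and 6.1, together with (2.4). The constants combine as
$$
\Big(\frac\beta{2\pi}\Big)^{2q}\cdot\frac{e^{-4\pi q\beta}}{2\beta}\cdot(32e^\pi N^2)^q\eta^4\cdot\frac{(8\pi/e)^{2q}}{4\pi^2\eta^4}=\mathcal N,
$$
and so
$$
\mathbb E[\Psi I]=\mathcal N\Big(\int F(u)e^{-\frac12\langle h,G_uh\rangle}e^{\alpha R(u)}d\nu_q(u)+o(1)\Big).
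$$

The same computation with $F=1$ and $h=0$ gives $\mathbb EI\le C\mathcal N$. By Lemma 3.3, it follows that $\mathbb P(\mathcal T)\le C\mathcal N$. Using Lemma 3.3 again, and then Proposition 3.1,
$$
|\mathbb E\Psi-\mathbb E[\Psi I]|\le o(1)\,\mathbb P(\mathcal T)+C\,\mathbb P(U\setminus\mathcal T)=o(\mathcal N).
$$
This proves the theorem. ∎

## Appendix A. Analysis of the lattice determinant

**Proposition A.1.** *Uniformly in $u\in K$,*
$$
\frac{\det'(-\Delta_N)}{(\det'J_N)^{1/2}}=(1+o(1))\,(32e^\pi N^2)^q\,\frac{\eta^4}{\det_\zeta J_u}.
$$

Consider the random walk on $\mathbb Z^2$ that jumps to each neighbor at rate one. Let $p_\tau(n)$ be its transition probability, and put $p(\tau)=p_\tau(0)$. Fourier inversion gives
$$
p_\tau(n)\le\frac C{1+\tau},\qquad p_\tau(n)\le\frac{C\tau}{|n|^4},\qquad p(\tau)=\frac1{4\pi\tau}+O(\tau^{-2}),\qquad p'(\tau)=O(\tau^{-2}).
$$
With $\mathbf K$ the complete elliptic integral, the square lattice Green function satisfies
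$$
\int_0^\infty e^{-\epsilon\tau}p(\tau)\,d\tau=\frac2{\pi(4+\epsilon)}\mathbf K\Big(\frac4{4+\epsilon}\Big)=\frac1{4\pi}\log\frac{32}\epsilon+o(1)\qquad(\epsilon\to0).
$$
Consequently, with $\gamma$ denoting Euler's constant,
$$
4\pi\int_0^T\Big(p-\frac14p'\Big)d\tau=\log(32T)+\gamma+\pi+o(1)\qquad(T\to\infty).
\tag{A.1}
$$

### A.1. The heat trace at short times

Let $\Theta_N(t)=\frac12\operatorname{Tr}e^{-tJ_N}-\operatorname{Tr}e^{t\Delta_N}$.

**Lemma A.2.** *For $0<t\le1$ and $\tau=N^2t$,*
$$
\Theta_N(t)=4\pi q\,\tau\Big(p(\tau)-\frac14p'(\tau)\Big)+O(\sqrt t),
$$
*uniformly in $N$ and $u\in K$.*

*Proof.* Let $\mathrm{pr}_x$ be the orthogonal projection onto $u(x)^\perp$. Then
$$
(J_Nv)_x=N^2\Big(4v_x-\sum_{y\sim x}\mathrm{pr}_xv_y\Big)-2B_N(x)v_x.
$$
Let $(x_{t'})$ be the walk on $\Lambda$ with rate $N^2$ per neighbor. By the Feynman–Kac formula, $\frac12\operatorname{Tr}e^{-tJ_N}$ is the sum over $x$ of the expectation, on paths from $x$ to $x$, of the weight
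$$
\exp\Big(2\int_0^tB_N(x_{t'})\,dt'\Big)\cdot\frac12\operatorname{tr}\big(\text{ordered product of the projections along the path}\big).
$$
The trace $\operatorname{Tr}e^{t\Delta_N}$ is the same sum with weight $1$. Non-contractible loops contribute at most $CN^2\sum_{k\neq0}p_\tau(Nk)\le Ct$ to either trace. We lift the remaining loops to the plane.

For such a loop, let $n$ be the number of jumps and $\varrho$ the maximal distance from $x$. Let $\Phi$ be the holonomy angle of parallel transport along the geodesic polygon traced by $u$.

The projection between neighboring tangent planes is parallel transport composed with $I-\epsilon_e\Pi_e$. Here $\Pi_e$ is an orthogonal projection of rank one, and
$$
\epsilon_e=\frac12|\nabla_eu|^2=\frac{B(x)}{2N^2}+O(\varrho N^{-2}).
$$
A rotation through $\Phi$ times a rank one orthogonal projection has trace $\cos\Phi$. So the half trace in the weight equals $\cos\Phi\,(1-\frac12\sum\epsilon_e)+O((\sum\epsilon_e)^2)$. The weight is therefore
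$$
1+2tB(x)-\frac{nB(x)}{4N^2}+O\Big(\big(t+nN^{-2}\big)\varrho+tN^{-2}+t^2+n^2N^{-4}+\Phi^2\Big).
\tag{A.2}
$$

To bound $\Phi$, note that the holonomy around a plaquette is $\pm N^{-2}B+O(N^{-3})$, with a fixed sign. Choose edge angles $\varpi_e$ with this curl that vanish on horizontal edges and on the column through $x$. At distance $\varrho$ from $x$ they are $O(\varrho/N)$, and their lattice divergence is $O(\varrho/N^2)$. We may take $\Phi=\sum\varpi_e$.

Along an unconditioned walk, this sum is a martingale with quadratic variation at most $Ct\varrho^2$, plus a drift at most $Ct\varrho$. Hence, for the unconditioned walk,
$$
\mathbf En^2\le C(\tau+\tau^2),\qquad\mathbf E\varrho^2\le Ct,\qquad\mathbf E\Phi^2\le Ct^2.
$$
Split a loop at time $t/2$, and use reversibility and the bound on $p_{\tau/2}$. The same estimates then hold on the event of return, with an extra factor $C/(1+\tau)$. Since $N^2/(1+\tau)\le1/t$, Cauchy–Schwarz shows that the errors in (A.2), summed over the $N^2$ sites, are $O(\sqrt t)$.

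Finally, the expectation of $n$ on the event of return is $\tau(p'+4p)$, and $\langle B^N\rangle=4\pi q+O(N^{-2})$. The explicit terms in (A.2) thus contribute
$$
4\pi q\Big(2\tau p-\frac\tau4(p'+4p)\Big)+O(t)
$$
to $\Theta_N(t)$, as claimed. ∎

### A.2. Convergence of the determinant

*Proof of Proposition A.1.* Let $\hat\Theta_N$ be $\Theta_N$ with the lowest $4q$ eigenvalues of $J_N$ and the zero eigenvalue of $\Delta_N$ omitted. The identity $\log y=\int_0^\infty(e^{-t}-e^{-yt})\,dt/t$ gives
$$
\log\frac{\det'(-\Delta_N)}{(\det'J_N)^{1/2}}=\int_0^\infty\big(\hat\Theta_N(t)+(2q-1)e^{-t}\big)\frac{dt}t .
\tag{A.3}
$$

By Lemma 2.1(i), $\hat\Theta_N$ converges to its continuum analogue $\hat\Theta$, with an exponentially decaying bound on each interval $[t_0,\infty)$. Letting $N\to\infty$ in Lemma A.2 shows that $\hat\Theta(t)=1-q+O(\sqrt t)$. By the definition of the zeta determinant,
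$$
\log\frac{\det_\zeta(-\Delta)}{\det_\zeta J_u}=\int_{t_0}^\infty\hat\Theta(t)\frac{dt}t+(1-q)(\log t_0+\gamma)+O(\sqrt{t_0}).
$$

Split (A.3) at a small fixed $t_0$. On $(0,t_0)$ the bracket is $\Theta_N(t)+O(t)$. By Lemma A.2 and (A.1), this interval contributes
$$
q\big(\log(32N^2t_0)+\gamma+\pi\big)+O(\sqrt{t_0})+o(1).
$$
Also $\int_{t_0}^\infty e^{-t}dt/t=-\log t_0-\gamma+O(t_0)$. The coefficients of $\log t_0+\gamma$ add up to $q-(1-q)-(2q-1)=0$. So (A.3) equals
$$
q\log(32e^\pi N^2)+\log\frac{\det_\zeta(-\Delta)}{\det_\zeta J_u}+O(\sqrt{t_0})+o(1).
$$
Let $N\to\infty$ and then $t_0\to0$. Kronecker's limit formula gives $\det_\zeta(-\Delta)=\eta^4$ on the unit square torus [OPS], and the proposition follows. ∎
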